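\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Circle diffeomorphisms with trivial centralizer]{Rotation numbers of circle diffeomorphisms with trivial centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which irrational numbers are rotation numbers of $C^\infty$ circle diffeomorphisms with trivial centralizer. For all the others, a generic Liouville number among them, every centralizer is uncountable.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
\noindent
Let $f$ be an orientation preserving $C^\infty$-diffeomorphism of $S^1=\R/\Z$. For $1\le r\le\infty$ its {\it centralizer} $Z^r(f)$ is the group of $C^r$-diffeomorphisms commuting with $f$. It is {\it trivial} when it consists of the iterates of $f$. For an irrational $\alpha\in(0,1)$, let $F_\alpha$ be the space of all such $f$ with rotation number $\alpha$, with the $C^\infty$-topology.

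Kopell \cite{K} found an open dense set of diffeomorphisms, all with periodic points, for which $Z^\infty(f)$ is trivial.

Without periodic points the centralizer tends to be large. The group $Z^1(f)$ is always uncountable. If $\alpha$ is Diophantine, then $Z^\infty(f)$ is a circle for every $f\in F_\alpha$, and for any $\alpha$ it is uncountable for a generic $f\in F_\alpha$ (\cite{H}, \cite{Y1}, \cite{Y2}). Nevertheless Yoccoz \cite{Y2} constructed $C^\infty$-diffeomorphisms without periodic points whose centralizer is trivial. Avila, Cheraghi and Eliad \cite{ACE} obtained analytic ones with trivial analytic centralizer. In these examples the rotation number is an outcome of the construction. This leaves the problem of finding the numbers $\alpha$ for which a trivial centralizer is possible. As far as we know, it was not even decided whether all Liouville numbers qualify.

We solve this problem in the $C^\infty$ class. Let $\alpha=[a_1,a_2,\ldots]$ have convergents $p_n/q_n$, and put $\alpha_n=[a_{n+1},a_{n+2},\ldots]$. For $K\ge2$ define
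\[
s_0(K)=1,\qquad s_n(K)=\min\Bigl\{s_{n-1}(K)+\log\frac1{\alpha_n},\ Ks_{n-1}(K)\Bigr\}.
\]
Without the second entry of the minimum, $s_n(K)$ would be $\log q_{n+1}+O(1)$. We set
\[
\cT=\Bigl\{\alpha;\ \lim_{n\to\infty}\frac{s_n(K)}{\log q_{n+1}}=0\ \text{ for every }K\ge2\Bigr\}.
\]

\begin{thm}
Let $\alpha\notin\cT$ be irrational. Then for every $f\in F_\alpha$ a subsequence of $f^{q_n}$ converges to the identity in the $C^\infty$-topology, and $Z^\infty(f)$ has the cardinality of the continuum.
\end{thm}

\begin{thm}
Let $\alpha\in\cT$. Then there is a dense set of $f\in F_\alpha$ such that $Z^{1+\gamma}(f)$ is trivial for every $\gamma>0$. In particular $Z^\infty(f)$ is trivial for these $f$.
\end{thm}

Thus $F_\alpha$ contains an element with trivial, or just countable, $C^\infty$-centralizer if and only if $\alpha\in\cT$. Theorem 2 fails for $\gamma=0$, as recalled above. The set $\cT$ is a dense but meagre set of Liouville numbers (Lemma 2). So, in contrast with smooth linearization, the conclusion of Theorem 1 holds both for almost every $\alpha$ and for generic $\alpha$.

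\section{Preliminaries}
\noindent
We write $R_t(x)=x+t$ and $R=R_\alpha$. The sup norm is $\lVert\cdot\rVert$, and $\langle t\rangle$ is the distance from $t$ to $\Z$. Put
\[
\delta_n=|q_n\alpha-p_n|=\alpha_0\alpha_1\cdots\alpha_n,\qquad
\lambda_n=\log\frac1{\delta_n},\qquad d_n=\log\frac1{\alpha_n},
\]
so that $\lambda_n=\lambda_{n-1}+d_n$. We use the classical relations $q_{n+2}\ge2q_n$, $\alpha_n\alpha_{n+1}<\frac12$ and
\begin{equation}\label{cf}
\frac1{2q_n}<\delta_{n-1}<\frac1{q_n},\qquad
\langle j\alpha\rangle\ge\delta_{n-1}\ \text{ for }0<|j|<q_n.
\end{equation}
In particular $\log q_{n+1}$ can be replaced by $\lambda_n$ in the definition of $\cT$. The number $\alpha$ is Diophantine exactly when $\lambda_{n+1}/\lambda_n$ is bounded.

\begin{lem}
Let $K\ge2$ and $\Phi_n(t)=\min\{t+d_n,Kt\}$, and let $t_m,\ldots,t_N$ be positive.

$(1)$ If $t_n\le\Phi_n(t_{n-1})$ for $m<n\le N$, then $t_N\le\max\{1,t_m\}\,s_N(K)$.

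$(2)$ If $t_n\ge\Phi_n(t_{n-1})$ for $m<n\le N$, then $t_N\ge\min\{1,t_m/s_m(K)\}\,s_N(K)$.
\end{lem}

\begin{proof}
Each $\Phi_n$ is increasing. It satisfies $\Phi_n(ct)\le c\,\Phi_n(t)$ for $c\ge1$, and the opposite inequality for $c\le1$. Since $s_m(K)\ge1$, both statements follow by induction.
\end{proof}

\begin{lem}
$(1)$ If $(\log\log q_n)/n\to\infty$, then $\alpha\in\cT$.

$(2)$ If $\alpha\in\cT$, then $\alpha$ is Liouville and $(\log q_n)/n\to\infty$.

$(3)$ The set $\cT$ is dense and meagre.
\end{lem}

\begin{proof}
Statement (1) follows from $s_n(K)\le K^n$, and it shows that $\cT$ is dense.

If $\alpha$ is Diophantine, then $\lambda_n\le K\lambda_{n-1}$ for some $K$ and all $n$. Lemma 1 (1) gives $\lambda_n=O(s_n(K))$, so $\alpha\notin\cT$. For any $\alpha$ we have $s_n(K)\ge s_{n-1}(K)+\min\{d_n,1\}$ and $d_n+d_{n+1}>\log2$. Hence $s_n(K)$ grows at least linearly, which completes (2).

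For each $N$, the irrationals with $q_n<e^n$ for some $n\ge N$ form a relatively open set. It is dense, because any finite expansion can be continued by a long block of ones. By (2), the intersection of these sets is disjoint from $\cT$.
\end{proof}

By Denjoy's theorem every $f\in F_\alpha$ is topologically conjugate to $R$. We shall quote two deeper facts about the conjugacy. If $\alpha$ is Diophantine, then it is a $C^\infty$-diffeomorphism (Herman \cite{H}, Yoccoz \cite{Y1}). For every irrational $\alpha$, the $C^\infty$-conjugates of $R$ are dense in $F_\alpha$ (Yoccoz \cite{Y2}).

For $f\in F_\alpha$, identified with its lift of translation number $\alpha$, put
\[
M_n=\max_x|f^{q_n}(x)-x-p_n|,\qquad m_n=\min_x|f^{q_n}(x)-x-p_n|.
\]
Part (1) of the next lemma belongs to Denjoy's theory; see \cite{KT}. Parts (2) and (3) are from \cite{Y1}; see also \cite{FK}.

\begin{lem} {\rm (Denjoy, Yoccoz)} Let $f\in F_\alpha$.

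$(1)$ The sequence $\lVert\log Df^{q_n}\rVert$ is bounded, and $M_n$ tends to $0$ exponentially fast.

$(2)$ For every $r\ge1$ there is $C$ such that $\lVert D^r\log Df^{q_{n+1}}\rVert\le Cm_n^{-r}$ for all $n$.

$(3)$ For every $K$ there is $C$ such that, for all large $n$,
\[
M_{n+1}\le M_n\,\frac{\alpha_{n+1}+CM_n^K}{1-CM_n^{1/2}}.
\]
\end{lem}

Yoccoz has a companion lower bound for $m_{n+1}$, but it is void when $\alpha_{n+1}$ is smaller than $CM_n^K$. These are the very levels that matter here. What carries us through them is the following theorem of Watanabe (\cite{W}, Theorem 1). It is proved by applying the growth lemma of Polterovich and Sodin \cite{PS} once at each level of the continued fraction.

\begin{lem} {\rm (Watanabe)} If $f$ is a $C^2$ circle diffeomorphism without periodic points, then $\lVert Df^j\rVert=o(j^2)$ as $j\to\infty$.
\end{lem}

Some other debts should be mentioned. Following the ratio $\log M_n/\log\delta_n$ from level to level is an idea of Fayad and Khanin \cite{FK}. The recursive form of $\cT$ is modelled on Yoccoz's condition for analytic linearization \cite{Y3}. The proof of Theorem 2 takes from the second theorem of \cite{W} the plan of creating a measured amount of distortion at selected levels, by a slow passage of a nearly periodic orbit. Since $\alpha$ is now prescribed, we carry out this plan by successive conjugations, in the manner of Anosov and Katok \cite{AK}.

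\section{Proof of Theorem 1}
\noindent
Let $f\in F_\alpha$ and put $L_n=\log(1/M_n)$. Constants may depend on $f$. The three lemmas of this section hold for every irrational $\alpha$.

\begin{lem}
There is $c>0$ such that $m_n\ge c\,\delta_n^3$ for all $n$.
\end{lem}

\begin{proof}
Let $I$ be an interval of length $m_n$ with endpoints $x$ and $f^{q_n}(x)-p_n$. The points $j\alpha$, $0\le j<q_n+q_{n+1}$, cut the circle into arcs of lengths $\delta_n$ and $\delta_{n+1}$. Since $f$ is conjugate to $R$, the intervals $f^j(I)$, $0\le j<2q_{n+1}$, therefore cover the circle. By Lemma 4,
\[
1\le\sum_{0\le j<2q_{n+1}}\lVert Df^j\rVert\,m_n\le Cq_{n+1}^3m_n\le C\delta_n^{-3}m_n. \qedhere
\]
\end{proof}

\begin{lem}
If $L_{n+1}/\lambda_n$ is unbounded, then a subsequence of $f^{q_n}$ converges to the identity in the $C^\infty$-topology.
\end{lem}

\begin{proof}
Let $u=f^{q_{n+1}}-\id-p_{n+1}$ and $k\ge1$. Lemma 3 (1), (2) and the chain rule give $\lVert D^{2k}u\rVert\le C_km_n^{-2k}$. By Lemma 5 and the Hadamard--Kolmogorov interpolation inequality,
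\[
\lVert D^ku\rVert\le C_k'\lVert u\rVert^{1/2}\lVert D^{2k}u\rVert^{1/2}
\le C_k''\exp\bigl(3k\lambda_n-\tfrac12L_{n+1}\bigr).
\]
Along a subsequence with $L_{n+1}/\lambda_n\to\infty$, this tends to $0$ for every $k$.
\end{proof}

\begin{lem}
For every $K\ge2$ there are numbers $t_n\le L_n$ such that $L_n-t_n\to0$ and, for all large $n$,
\[
t_{n+1}\ge\min\{t_n+d_{n+1},\,Kt_n\}.
\]
\end{lem}

\begin{proof}
Apply Lemma 3 (3) with the exponent $K+1$, and let $n$ be large. If $\alpha_{n+1}\ge M_n^K$, then
\[
M_{n+1}\le M_n\alpha_{n+1}\frac{1+CM_n}{1-CM_n^{1/2}}.
\]
Hence $L_{n+1}\ge L_n+d_{n+1}-e_n$, where $e_n=C'M_n^{1/2}$. If $\alpha_{n+1}<M_n^K$, then $M_{n+1}\le2M_n^{K+1}\le M_n^K$, so $L_{n+1}\ge KL_n$. The series $\sum e_n$ converges by Lemma 3 (1), and $t_n=L_n-\sum_{j\ge n}e_j$ has the required properties.
\end{proof}

Now let $\alpha\notin\cT$. By Lemma 6 we may assume that there is $B$ with
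\begin{equation}\label{B}
L_{n+1}\le B\lambda_n\quad\text{for all }n.
\end{equation}
For some $K_0$ the ratio $s_n(K_0)/\lambda_n$ does not tend to $0$. By Lemma 7 and Lemma 1 (2), $L_n/s_n(K_0)$ is bounded away from $0$ for large $n$. So there is $c\in(0,1)$ such that $L_n\ge2c\lambda_n$ for infinitely many $n$.

Take $K>\max\{2,B/c\}$ and the corresponding sequence $t_n$ of Lemma 7. Then $t_n\ge c\lambda_n$ for some arbitrarily large $n$. Whenever this holds for a large $n$, we get from \eqref{B}
\[
Kt_n>B\lambda_n\ge L_{n+1}\ge t_{n+1}.
\]
Lemma 7 then forces $t_{n+1}\ge t_n+d_{n+1}\ge c\lambda_{n+1}$. By induction,
\[
c\lambda_{n+1}\le t_{n+1}\le L_{n+1}\le B\lambda_n
\]
for all large $n$. Thus $\alpha$ is Diophantine, $f$ is $C^\infty$-conjugate to $R$, and again $f^{q_n}\to\id$ in the $C^\infty$-topology.

Finally, consider the closure of $\{f^j;\,j\in\Z\}$ in the Polish group of $C^\infty$-diffeomorphisms. It is a closed subgroup contained in $Z^\infty(f)$, and we have shown that it has no isolated points. Hence it has the cardinality of the continuum, and so has $Z^\infty(f)$. \qed

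\section{Proof of Theorem 2}
\noindent
Let $\alpha\in\cT$. At selected levels we shall insert a bump into the conjugacy, and repeat it along a long piece of an orbit of $R$. The diffeomorphism changes only at the two ends of this piece. They lie where the earlier bumps have magnified the circle, so the change is small. Most copies of the bump are not magnified at all, and they serve as marks which a commuting diffeomorphism has to match with great precision.

We begin with the shape of the bump.

\begin{lem}
For each $\tau>0$ there are a smooth function $W_\tau>0$ on $\R$ and a diffeomorphism $V_\tau$ of $\R$ with $DV_\tau=W_\tau\circ V_\tau$, having the following properties.

$(1)$ $V_\tau(u)=u$ for $|u|\ge1$, $V_\tau(u)=(1+\tau)u$ for $|u|\le\frac1{4(1+\tau)}$, and $DV_\tau\le1+\tau$.

$(2)$ $W_\tau-1$ is supported in $(-1,1)$, and $\lVert W_\tau-1\rVert_{C^r}\le C_r\tau$ with $C_r$ independent of $\tau$.

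$(3)$ Put $\Psi_\tau=\log DV_\tau$. For every $z\in\R$ there is an interval in $[-1,1]$, of length at least $\frac1{20(1+\tau)}$, on which
\[
\Psi_\tau(u)-\Psi_\tau(u+z)\ge\min\Bigl\{\frac{\tau|z|}2,\ \frac{\tau}{20(1+\tau)}\Bigr\}.
\]
\end{lem}

\begin{proof}
Fix even smooth functions $\varphi,\chi:\R\to[0,1]$ as follows. The function $\varphi$ is supported in $(-\frac12,\frac12)$, equals $1$ on $[-\frac14,\frac14]$ and is non-increasing on $[0,\infty)$. On $[0.3,0.4]$ it satisfies $\varphi\ge\frac12$ and $D\varphi\le-1$. The function $\chi$ is supported in $\{\frac12<|x|<1\}$ and equals $1$ on some interval.

Put $W=W_\tau=1+\tau\varphi-\mu\chi$, where $\mu\in(0,1)$ is determined by
\[
\int_0^1\frac{\mu\chi}{1-\mu\chi}=\int_0^1\frac{\tau\varphi}{1+\tau\varphi}.
\]
Such a $\mu$ exists because the left side increases from $0$ to $\infty$ with $\mu$. The equation gives $\mu\int_0^1\chi\le\tau$, hence (2). It also says that $\int_0^11/W=1$. So the inverse $V=V_\tau$ of $x\mapsto\int_0^x1/W$ satisfies (1).

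Since $\Psi_\tau$ is even, we may assume $z\ge0$ in (3). Take the interval $V^{-1}([0.3,0.35])$, which is long enough by (1). For $u$ in it put
\[
x=V(u),\qquad x'=V(u+z),\qquad y=\min\{(1+\tau)z/2,\ 1/20\}.
\]
We have $W\ge(1+\tau)/2$ on $[0.3,0.4]$, so $x'\ge x+y$. Therefore $W(x')\le1+\tau\varphi(x+y)\le W(x)-\tau y$, and
\[
\Psi_\tau(u)-\Psi_\tau(u+z)=\log\frac{W(x)}{W(x')}\ge1-\frac{W(x')}{W(x)}\ge\frac{\tau y}{1+\tau}. \qedhere
\]
\end{proof}

The levels will be taken from the following set. Put $c_0=16^{-15}$.

\begin{lem}
There is an infinite set $\cN$ of positive integers such that any two consecutive elements $n<n'$ satisfy $q_{n'}\ge16q_n$ and $\delta_{n'-1}\ge c_0\delta_n$.
\end{lem}

\begin{proof}
Call $n$ large if $a_{n+1}\ge16$. Let $\cN$ consist of the large $n$, together with the multiples $n$ of $8$ for which none of $n+1,\ldots,n+7$ is large. If $n$ is large, then $q_{n'}\ge q_{n+1}\ge16q_n$. Otherwise $n'\ge n+8$, with the same conclusion. Any $15$ consecutive positive integers contain an element of $\cN$, and $\alpha_m>1/16$ for $m\notin\cN$. This gives the second inequality.
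\end{proof}

Since $\alpha\in\cT$, there are integers $N_4<N_5<\cdots$ such that $s_n(k^3)\le\lambda_n/k^3$ for $n\ge N_k$. For $n\ge N_4$ let $k(n)$ be the largest $k$ with $N_k\le n$. This function is non-decreasing and unbounded, and $k(n+1)\le k(n)+1$.

Choose $n_0\in\cN$ with $n_0\ge N_4$ and $\delta_{n_0}\le c_0$. Put $A_1=1$ and $\eps_1=\delta_{n_0}$. Given $n_{i-1}$, $A_i$ and $\eps_i$, define
\begin{gather*}
K_i=k(n_{i-1}),\qquad n_i=\min\{n\in\cN;\ A_i\delta_n<\eps_i^{K_i}\},\qquad \eps_{i+1}=\eps_i^{K_i+2},\\
\tau_i=\frac{\eps_{i+1}^{K_i}}{A_i\delta_{n_i}},\qquad A_{i+1}=(1+\tau_i)A_i,\qquad b_i=\frac{4\eps_{i+1}}{A_i}.
\end{gather*}
We abbreviate
\[
Q_i=q_{n_i},\qquad w_i=\delta_{n_i-1},\qquad \ell_i=\eps_i/A_i.
\]
By induction, for all $i\ge1$,
\begin{equation}\label{H}
\eps_i^{K_i}\le A_i\delta_{n_{i-1}}\le\eps_i^{1/2}.
\end{equation}
Indeed, this is clear for $i=1$. If it holds for $i$, then $n_i>n_{i-1}$, so $K_{i+1}\ge K_i\ge4$. Moreover
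\begin{equation}\label{after}
A_{i+1}\delta_{n_i}=A_i\delta_{n_i}+\eps_{i+1}^{K_i}
\end{equation}
lies between $\eps_{i+1}^{K_{i+1}}$ and $2\eps_i^{K_i}\le\eps_{i+1}^{1/2}$.

It follows that $K_i\to\infty$, $\sum\eps_i<10^{-3}$ and $Q_{i+1}\ge16Q_i$, and that $b_i$ decreases. The minimality of $n_i$ and Lemma 9 give $A_iw_i\ge c_0\eps_i^{K_i}$. Together with the definitions and \eqref{H}, this yields
\begin{equation}\label{sizes}
A_iw_i\ge\eps_i^{K_i+1},\qquad b_i\le4\eps_iw_i,\qquad
\frac{\tau_i}{1+\tau_i}\ge\eps_{i+1}^{K_i},\qquad \ell_{i+1}=\frac{b_i}{4(1+\tau_i)}.
\end{equation}

The next lemma is where the arithmetic condition is used.

\begin{lem}
For every $p>0$ we have $w_i\le\eps_{i+1}^{pK_{i+1}}$ for all large $i$.
\end{lem}

\begin{proof}
Put $T_i=\log(1/\eps_i)$, and $t_n=-\log(A_i\delta_n)$ for $n_{i-1}\le n<n_i$. For these $n$, \eqref{H} and \eqref{sizes} give
\[
T_i/2\le t_n\le(K_i+1)T_i.
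\]
By \eqref{after}, $t_{n_i}\le K_iT_{i+1}=K_i(K_i+2)T_i$. So for $n_{i-1}<n\le n_i$,
\[
t_n\le2K_i(K_i+2)\,t_{n-1}\le K_i^3\,t_{n-1}.
\]
Also $t_n\le t_{n-1}+d_n$, because the $A_i$ increase.

Let $N=n_i-1$ and $k=k(N)$. Then $K_l\le k$ for $l\le i$, and $K_{i+1}\le k+1$. Lemma 1 (1) gives $t_N\le t_{n_0}s_N(k^3)\le t_{n_0}\lambda_N/k^3$. Hence
\[
K_{i+1}T_{i+1}\le(k+1)(k+2)T_i\le\frac{2(k+1)(k+2)\,t_{n_0}}{k^3}\,\lambda_N.
\]
Here $\lambda_N=\log(1/w_i)$, and $k\to\infty$ as $i\to\infty$.
\end{proof}

We now define the conjugacies. Let $v_i$ be the circle diffeomorphism equal to $b_iV_{\tau_i}(\theta/b_i)$ for $|\theta|\le b_i$ and to the identity elsewhere. The intervals $j\alpha+(-b_i,b_i)$, $0\le j<Q_i$, will be called the {\it floors} of stage $i$, and $U_i$ denotes their union. By \eqref{cf} their centres are at mutual distance at least $w_i$, which exceeds $8b_i$ by \eqref{sizes}. Put
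\[
\kappa_i=\prod_{0\le j<Q_i}R^jv_iR^{-j},\qquad P_1=\id,\qquad P_{i+1}=P_i\kappa_i,\qquad f_i=P_iRP_i^{-1}.
\]
Products denote composition, and the factors of $\kappa_i$ have disjoint supports. Lemma 8 (1), the last relation in \eqref{sizes} and the inequality $b_i\le\ell_i$ show inductively that
\begin{equation}\label{linear}
DP_i\le A_i\ \text{ everywhere},\qquad P_i(\theta)=A_i\theta\ \text{ for }|\theta|\le\ell_i.
\end{equation}

\begin{lem}
The $f_i$ converge in the $C^\infty$-topology to some $f\in F_\alpha$, and $f\to R$ as $n_0\to\infty$. The $P_i$ converge uniformly to a homeomorphism $P$ with $fP=PR$.
\end{lem}

\begin{proof}
Let $\sigma=q_{n_i}\alpha-p_{n_i}$, so that $R^{Q_i}=R_\sigma$ and $|\sigma|=\delta_{n_i}$. The products $\kappa_i$ and $R\kappa_iR^{-1}$ have the factors with $1\le j<Q_i$ in common. Therefore
\[
\kappa_iR\kappa_i^{-1}=\zeta_iR,\qquad\text{where}\quad \zeta_i=(v_iR_\sigma v_i^{-1})R_{-\sigma}.
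\]
Thus $f_{i+1}=\xi_if_i$ with $\xi_i=P_i\zeta_iP_i^{-1}$. The support of $\zeta_i$ lies in $\{|\theta|\le b_i+\delta_{n_i}\}$. This is contained in $[-\ell_i,\ell_i]$, where $P_i$ is multiplication by $A_i$.

The map $v_iR_\sigma v_i^{-1}$ is the time-one map of the vector field $\sigma W_{\tau_i}(\theta/b_i)$. Put $\hat\sigma=A_i\sigma$. After rescaling by $A_i$ and passing to a frame moving with speed $\hat\sigma$, we see that $\xi_i$ is the time-one map of the non-autonomous field
\[
X_t(x)=\hat\sigma\,(W_{\tau_i}-1)\Bigl(\frac{x-(1-t)\hat\sigma}{4\eps_{i+1}}\Bigr),\qquad0\le t\le1.
\]
This field is supported in $[-\eps_i,\eps_i]$. Since $|\hat\sigma|\tau_i=\eps_{i+1}^{K_i}$, Lemma 8 (2) gives
\[
\lVert X_t\rVert_{C^r}\le C_r\eps_{i+1}^{K_i-r}.
\]
For each $r$ these bounds are summable in $i$, and their sum tends to $0$ as $n_0\to\infty$. Concatenating the fields and applying Gronwall's inequality, we find that $\xi_i\cdots\xi_1$ converges in every $C^r$ to a diffeomorphism, which tends to the identity as $n_0\to\infty$. The rotation number is continuous, so the limit $f$ of the $f_i$ lies in $F_\alpha$.

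By \eqref{linear}, $\lVert P_{i+1}-P_i\rVert\le2A_ib_i=8\eps_{i+1}$. So $P_i$ converges uniformly to a continuous map $P$, and $fP=PR$. Let $h$ be a homeomorphism with $hf=Rh$. Then $hP$ is continuous and commutes with $R$, so it is a rotation. Hence $P$ is a homeomorphism.
\end{proof}

\noindent
{\it Proof of Theorem 2.}

\noindent
The property in the theorem is invariant under $C^\infty$-conjugacy, and the conjugates of $R$ are dense in $F_\alpha$. By Lemma 11 it is therefore enough to prove the property for the map $f$ just constructed.

Let $0<\gamma<1$ and $g\in Z^{1+\gamma}(f)$. The map $P^{-1}gP$ commutes with $R$, so $gP=PR_\beta$ for some $\beta$. The function $G=\log Dg$ is $\gamma$-H\"older, say with constant $H$. We fix a large $i$ and write $b=b_i$, $\tau=\tau_i$, $\Psi=\Psi_{\tau_i}$.
\vspace{2mm}

\noindent
$\star$ {\bf Avoiding the later stages.}
Let $E$ be the set of $\theta$ such that neither $\theta$ nor $\theta+\beta$ lies in $\bigcup_{l>i}U_l$. Outside this union $P=P_{i+1}$. Hence $g(P_{i+1}(\theta))=P_{i+1}(\theta+\beta)$ on $E$. Call $\theta$ {\it good} if it is a non-isolated point of $E$; this excludes only countably many points of $E$. Differentiating along $E$, we obtain at every good point
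\begin{equation}\label{coc}
G(P_{i+1}(\theta))=\log DP_{i+1}(\theta+\beta)-\log DP_{i+1}(\theta).
\end{equation}

Let $I$ be an interval with $|I|\ge\ell_{i+1}/5$, and let $l>i$. At most $|I|/w_l+2$ floors of stage $l$ meet $I$. Since $\eps_{l+1}\le\eps_l\eps_{i+1}$ and $A_l\ge A_{i+1}$, we have $b_l\le4\eps_l\ell_{i+1}\le20\eps_l|I|$. Using \eqref{sizes},
\[
|I\cap U_l|\le2b_l\Bigl(\frac{|I|}{w_l}+2\Bigr)\le88\,\eps_l|I|.
\]
The same bound holds for $I+\beta$. Summing over $l$, we conclude that {\it the good points fill at least three quarters of the measure of $I$}.
\vspace{2mm}

\noindent
$\star$ {\bf Avoiding the earlier stages.}
We count the integers $a\in[0,Q_i)$ for which $a\alpha$ or $a\alpha+\beta$ is within distance $5b$ of $\bigcup_{l<i}U_l$. The $5b$-neighbourhood of a floor of stage $l<i$ has length at most $12b_l$. By \eqref{cf} it contains at most $24b_lQ_i+1$ of the points $a\alpha$, and the same bound holds for the points $a\alpha+\beta$. Also $Q_lb_l\le4\eps_l$ by \eqref{cf} and \eqref{sizes}. So the number of such $a$ is at most
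\[
2\sum_{l<i}(96\,\eps_lQ_i+Q_l)\le\Bigl(0.192+\frac2{15}\Bigr)Q_i<\frac{Q_i}3.
\]
We can therefore fix an integer $a\in[Q_i/4,3Q_i/4]$ which is not among them.

Put $J=a\alpha+[-3b,3b]$. The map $\kappa_i$ moves points by less than $2b$, and $P_i$ is the identity outside $\bigcup_{l<i}U_l$. Hence $P_{i+1}=\kappa_i$ on $J$ and on $J+\beta$.
\vspace{2mm}

\noindent
$\star$ {\bf Matching the marks.}
The interval $J$ contains one floor of stage $i$ and meets no other, so $\kappa_i(J)=J$. The interval $J+\beta$ meets at most one floor of stage $i$. If it meets the floor centred at $a'\alpha$, define $z\in(-4,4)$ by
\[
a\alpha+\beta=a'\alpha+bz\pmod1.
\]
If it meets none, put $z=4$. In both cases \eqref{coc} reads
\[
G(\kappa_i(\theta))=\Psi(u+z)-\Psi(u)\qquad\text{for good }\theta=a\alpha+bu,\ |u|\le3.
\]

The conditions $|u|\ge1$ and $|u+z|\ge1$ hold on at least one third of $J$, hence at some good point. There the right side vanishes. Since $|J|\le w_i$, it follows that
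\[
|\Psi(u+z)-\Psi(u)|\le Hw_i^\gamma
\]
at every good point of $J$. The interval of Lemma 8 (3) corresponds to a subinterval of $J$ of length at least $\frac b{20(1+\tau)}=\ell_{i+1}/5$, so it contains a good point. Therefore
\[
\min\Bigl\{\frac{\tau|z|}2,\ \frac\tau{20(1+\tau)}\Bigr\}\le Hw_i^\gamma.
\]
By \eqref{sizes} and Lemma 10, $w_i^\gamma(1+\tau)/\tau\to0$ as $i\to\infty$. So for large $i$ we get $|z|\le2Hw_i^\gamma/\tau<1$. In particular $J+\beta$ does meet a floor, and the integer $j_i=a'-a$ satisfies
\[
|j_i|\le\tfrac34Q_i,\qquad\langle\beta-j_i\alpha\rangle\le2Hw_i^\gamma\,b_i/\tau_i.
\]

By definition $b_i/\tau_i=4\eps_{i+1}^{1-K_i}\delta_{n_i}$. By \eqref{H} and \eqref{sizes},
\[
\delta_{n_i}\le1/A_{i+1}\le\eps_{i+1}^{-K_{i+1}-1}w_{i+1}.
\]
Using Lemma 10 once more, we obtain for all large $i$
\[
\langle\beta-j_i\alpha\rangle\le8Hw_i^\gamma\eps_{i+1}^{-2K_{i+1}}w_{i+1}<\tfrac12w_{i+1}.
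\]

Comparing two consecutive stages, we find
\[
\langle(j_{i+1}-j_i)\alpha\rangle<w_{i+1},\qquad|j_{i+1}-j_i|\le\tfrac34(Q_{i+1}+Q_i)<Q_{i+1}.
\]
By \eqref{cf} this forces $j_{i+1}=j_i$. So $j_i$ is eventually equal to some integer $j$. Letting $i\to\infty$ gives $\beta=j\alpha\pmod1$, that is, $g=f^j$. \qed

\end{document}
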